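\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\zb}{{\bar z}}
\newcommand{\ws}{w^{\rm s}}
\newcommand{\wg}{w^{\rm r}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Sharp Regularity at the Singular Points of the Landau-Lifshitz-Gilbert Equation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite energy data for the Landau-Lifshitz-Gilbert equation in $\R^2$, with values in any smooth closed oriented surface, are known to generate a global solution with finitely many singular points. We show that this solution is $C^1$ and $H^2_{\rm loc}$ in space at every positive time, the singular points included. At a singular point $(x_0,T)$, either the energy concentrates at exactly the scale $(T-t)/|\log(T-t)|^2$ and $\nabla u(\cdot,T)$ has exactly a logarithmic modulus of continuity, or both quantities improve by a power. We assume no symmetry or smallness, and nothing about the number or orientation of the bubbles.
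\end{abstract}

\section{Introduction}

In the theory of Landau and Lifshitz, a ferromagnet is described by a field of unit vectors. This field precesses about an effective field and, through Gilbert damping, relaxes toward it. At short distances the effective field is governed by the exchange energy
\[
E(u;\Omega)=\frac12\int_\Omega|\nabla u|^2 .
\]
Ko \cite{K} kept only this term and replaced the unit sphere by a smooth compact hypersurface of $\R^3$ with unit normal $\mathbf n$. The resulting Landau-Lifshitz-Gilbert equation (LLG) is $u_t=\mathbf n\wedge\Delta u-\alpha\,\mathbf n\wedge(\mathbf n\wedge\Delta u)$. It is the case $\beta=1$, $J=\mathbf n\wedge{}$, of
\begin{equation}\label{llg}
u_t=(\alpha+\beta J)\,\tau(u),\qquad \alpha>0,\quad\beta\in\R .
\end{equation}
Here $u(t)$ maps $\R^2$ into a smooth closed connected oriented surface $\mN$ in a Euclidean space, $J$ is rotation by a right angle in $T\mN$, and $\tau(u)$ is the tangential part of $\Delta u$. The case $\beta=0$ is the harmonic map heat flow.

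The main theorem of \cite{K} gives, for data in $H^1(\R^2,\mN)$, a solution that is smooth off a set of locally finite two-dimensional parabolic Hausdorff measure. (We take $H^1(\R^2,\mN)$ to consist of the maps that differ from a constant by an $H^1$ function.) The size of the singular set is now understood. Guo and Hong \cite{GH} and Harpes \cite{H} obtained finite singular sets for the round sphere. Li and Zhao \cite[Theorem 1.1]{LZ} proved the following for every compact K\"ahler target: each datum in $H^1(\R^2,\mN)$ has a global weak solution of bounded energy that is smooth for $t>0$ except at finitely many points, at each of which energy concentrates. Wei, Zhang and Zhou \cite{WZZ} showed that such points do occur.

It remains to determine how regular the solution is \emph{at} these points. For a singular point $(x_0,T)$ and a small $E_*>0$, define the concentration scale
\[
\lambda_u(t)=\inf\big\{r>0:\ E\big(u(t);B_{\sqrt{T-t}}(x_0)\setminus B_r(x_0)\big)\le E_*\big\}.
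\]
Our main result is the following.

\begin{theorem}\label{main}
For every datum in $H^1(\R^2,\mN)$, equation \eqref{llg} has a global weak solution that is smooth for $t>0$ away from finitely many points and satisfies
\[
u(\cdot,t)\in C^1(\R^2)\cap H^2_{\rm loc}(\R^2)\qquad\text{for every }t>0 .
\]
At each singular point $(x_0,T)$ exactly one of the following holds, for all sufficiently small $E_*$, as $t\uparrow T$ and $x\to x_0$.
\begin{itemize}
\item[(A)] $\displaystyle\lambda_u(t)\asymp\frac{T-t}{|\log(T-t)|^2}$ \ and \ $\displaystyle|\nabla u(x,T)-\nabla u(x_0,T)|\asymp\frac1{\big|\log|x-x_0|\big|}$.
\item[(B)] $\lambda_u(t)\lesssim(T-t)^{1+\kappa_0}$, and $u(\cdot,T)$ is $C^{1,\kappa_0}$ near $x_0$.
\end{itemize}
The exponent $\kappa_0>0$ depends only on $\mN$, $\alpha$, $\beta$ and a bound for the energy.
\end{theorem}

\begin{corollary}\label{cor}
At every singular time $T$, as $t\uparrow T$,
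\[
\|\nabla u(t)\|_{L^\infty}\gtrsim\frac{|\log(T-t)|^2}{T-t}.
\]
\end{corollary}

Both statements are sharp for every $\alpha$ and $\beta$. For the round sphere, \cite{WZZ} constructs solutions with $\|\nabla u(t)\|_{L^\infty}\asymp|\log(T-t)|^2/(T-t)$. This speed excludes (B), so for these solutions $u(\cdot,T)$ belongs to no class $C^{1,s}$ with $s>0$. Our argument is local, and it applies to any isolated singularity of bounded energy.

For $\beta\ne0$ we know of no earlier result giving even the continuity of $u(\cdot,T)$ for general data. For the heat flow, Topping \cite{T2} showed that continuity can fail for a smooth target of higher dimension, and he conjectured that it holds for analytic targets. It has been proved for almost holomorphic flows by Song and Waldron \cite{SW} (see also \cite{HLS}), for the round sphere by Waldron \cite{W2}, and for analytic targets and isolated bubbles by Rupflin, Waldron and Woodward \cite{RWW}. The rate in (A) was predicted formally in \cite{BHK}. Solutions with this rate were constructed in \cite{RS,DPW} for the heat flow and in \cite{XZ,WZZ} for LLG. Those of \cite{RS} are known to lie in $H^2$ at the singular time. The formal analysis also predicts the faster rates $(T-t)^k|\log(T-t)|^{-2k/(2k-1)}$, $k\ge2$. We do not prove that these exhaust case (B).

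Three difficulties arise in the setting of \cite{K}. The Schr\"odinger term removes Struwe's monotonicity formula and the maximum principle. The target has no symmetry and need not be analytic. Finally, holomorphic and antiholomorphic bubbles may form at one point and exert forces on each other. The ingredients that replace the missing tools are:
(i) a bound in BMO for the logarithms of the two energy densities, which separates the orientations;
(ii) a representation of the solution outside the parabola $|x-x_0|^2=T-t$ as a linear wave of heat produced by a point dipole;
(iii) a law of motion for this dipole that holds whatever the bubbles inside may be.

Ingredient (i) builds on Topping's work \cite{T1}. From it come the repulsion estimate through the Hopf differential, the use of regularized logarithms, and the isoperimetric approach to quantization. Waldron \cite{W1} splits a map into almost holomorphic and almost antiholomorphic pieces, and our Lemma \ref{quant} is in that spirit. The law in (iii) is the one found for a single bubble in \cite{BHK,DPW,WZZ}. Our envelope in scale is modeled on Tao's frequency envelopes \cite{Tao}.

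Section \ref{setting} fixes notation. Section \ref{elliptic} treats a single time slice, and Section \ref{flow} proves the main result.

\section{The Complex Setting}\label{setting}
\subsection{Notation and Definitions}

We write $z=x_1+ix_2$. The disc $B_r$ is centered at $0$, and $kD$ is the concentric dilate of a disc $D$. The mean of $\phi$ over $|z|=r$ is $[\phi]_r$, so that
\begin{equation}\label{stokes}
\int_{B_r}\phi_\zb=\pi[z\phi]_r,\qquad\int_{B_r}\phi_z=\pi[\zb\phi]_r .
\end{equation}
We fix a radial nonincreasing cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. The area of $\mN$ is $|\mN|$.

With $J$ as multiplication by $i$, $T\mN$ is a Hermitian line bundle. Its product $\langle\cdot,\cdot\rangle$ is linear in the first slot. After rescaling time, \eqref{llg} reads
\[
u_t=c\tau,\qquad c=\alpha+i\beta,\quad|c|=1 .
\]
Put $u_z=\frac12(u_{x_1}-iu_{x_2})$, $u_\zb=\frac12(u_{x_1}+iu_{x_2})$, and
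\[
f=|u_z|,\qquad g=|u_\zb|,\qquad\Phi=\langle u_z,u_\zb\rangle .
\]
The energy density is $e=f^2+g^2$, the Jacobian is $f^2-g^2$, and $|\Phi|=fg$. For the covariant derivative along $u$ we have $\tau=4\nabla_\zb u_z=4\nabla_zu_\zb$. Hence $|\Phi_\zb|\lesssim|\tau||\nabla u|$, and along the flow
\begin{equation}\label{bal}
\partial_tg^2=2\Re\partial_\zb\langle u_t,u_\zb\rangle-\tfrac\alpha2|\tau|^2,\qquad
\partial_tf^2=2\Re\partial_z\langle u_t,u_z\rangle-\tfrac\alpha2|\tau|^2 .
\end{equation}
The \emph{reflection} $z\mapsto\zb$ preserves the equation and exchanges $f$ and $g$. Every statement below has a reflected version, which we use freely.

\subsubsection*{The Coordinate $w$}
Given $y\in\mN$, choose a smooth function $\Xi:\mN\to\mathbb C$ that is a holomorphic coordinate centered at $y$ on a neighborhood of a closed coordinate disc $\overline V$. We arrange that the metric there is $\varrho|d\Xi|^2$ with $\varrho=1+O(|\Xi|^2)$. Put $w=\Xi(u)$. The trace-free Hessian of $\Xi$ vanishes at $y$, so the chain rule gives
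\begin{equation}\label{lap}
\Delta w=K+\mathcal T,\qquad K=(\Delta_\mN\Xi)(u)\,e,\qquad|\mathcal T-d\Xi(\tau)|\lesssim|u-y||\Phi| .
\end{equation}
Since $d\Xi$ is complex linear on $V$, along the flow
\begin{equation}\label{heat}
w_t-c\Delta w=-cK+\mathcal R,\qquad|\mathcal R|\lesssim|u-y|(|\tau|+|\Phi|).
\end{equation}
Where $u\in V$, we have $K=0$ and $\mathcal R=4c\Gamma(w)w_zw_\zb$, with $\Gamma=\partial\log\varrho$.

Next choose $h\in C^\infty(\mN)$ with $\Delta_\mN h=2$ on $V$ and $h=\frac12|\Xi|^2+O(|\Xi|^4)$ near $y$. To find it, solve Poisson's equation in the chart and subtract a harmonic polynomial. Let $Y=(\nabla h)(u)$ and $k_0=\frac12\Delta_\mN h$. Then $k_0=1$ on $V$, $\int_\mN k_0=0$, and $|Y|\lesssim|u-y|$. The trace-free Hessian of $h$ vanishes to second order at $y$, so
\begin{equation}\label{virial}
4\,\partial_z\langle u_\zb,Y\rangle=\langle\tau,Y\rangle+4k_0(u)g^2+O(|u-y|^2|\Phi|).
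\end{equation}
Where $u\in V$, we have $\langle v,Y\rangle=d\Xi(v)\,(\bar w+O(|w|^3))$. All these choices can be made uniformly in $y$.

\subsection{Small Energy Estimates and Two Tools}
Fix $E_0>0$ small enough for Lemmas \ref{small} and \ref{log}. The first lemma is standard; see Appendix A.

\begin{lemma}\label{small}
Let $D$ be a disc with center $x$ and radius $r$, and let $y\in\mN$.
\begin{itemize}
\item[(a)] If $u$ is smooth and $E(u;D)\le E_0$, then
\[
\|u-y\|_{L^\infty(\frac12D)}+\|\nabla u\|_{L^2(\frac12D)}\lesssim r^{-1}\|u-y\|_{L^2(D)}+r\|\tau\|_{L^2(D)} .
\]
\item[(b)] If $u$ is a smooth solution on $D\times[t_0-r^2,t_0]$ with $\sup_tE(u(t);D)\le E_0$, then for $k\ge0$
\[
|\nabla^k(u-y)(x,t_0)|\lesssim_kr^{-k-1}\sup_t\|u(t)-y\|_{L^2(D)} .
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{degree}
Let $U$ be a finite union of discs, let $\mathcal M$ be $\mN$ or $\mN\setminus\overline V$, and put $\ell=\int_{\partial U\cap u^{-1}(\mathcal M)}|\nabla u|$. There is an integer $n$ such that, for all continuous $k$ vanishing off $\mathcal M$,
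\[
\Big|\int_Uk(u)(f^2-g^2)-n\int_\mN k\Big|\lesssim\ell^2\sup|k| .
\]
\end{lemma}
\begin{proof}
The first integral equals $\int_\mN k\,d$, where $d$ is the integer valued degree function of $u|_U$. By Stokes' theorem, the total variation of $d$ in $\mathcal M$ is at most $\ell$. Let $n$ be an integer nearest to the mean $\bar d$ of $d$ over $\mathcal M$. Then $|d-n|\le|d-n|^2\le4|d-\bar d|^2$, and the Sobolev-Poincar\'e inequality gives $\int_{\mathcal M}|d-\bar d|^2\lesssim\ell^2$.
\end{proof}

Applying this to $U=B_r$ for $1<r<2$ and integrating against $-\chi'(r)$, we get
\begin{equation}\label{jac}
\dist\Big(\int\chi(f^2-g^2),|\mN|\Z\Big)\lesssim E(u;B_2\setminus B_1).
\end{equation}

\begin{lemma}\label{log}
For $\delta>0$, the function $\phi=\log(1+f^2/\delta^2)$ satisfies
\begin{equation}\label{logeq}
\Delta\phi=\mu+\operatorname{div}X,\qquad\mu\ge-C(e+|\tau|^2/\delta^2),\qquad|X|\le C|\tau|/\delta .
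\end{equation}
If $D$ has radius $r$, $E(u;2D)\le E_0$ and $\|\tau\|_{L^2(2D)}\lesssim\delta$, then
\begin{equation}\label{revh}
\|f\|_{L^2(D)}\lesssim r\sup_{x\in D}\exp\fint_{B_r(x)}\log(f+\delta).
\end{equation}
\end{lemma}
\begin{proof}
Put $S=u_z$ and $Q=\delta^2+|S|^2$. In a line bundle $|\langle S',S\rangle|=|S'||S|$, and direct differentiation gives
\[
\partial_z\partial_\zb\log Q=\frac{\delta^2(|\nabla_zS|^2-|\nabla_\zb S|^2)}{Q^2}+\frac{\langle[\nabla_\zb,\nabla_z]S,S\rangle}{Q}+2\Re\partial_z\frac{\langle\nabla_\zb S,S\rangle}{Q}.
\]
Since $\nabla_\zb S=\tau/4$ and the curvature term is $O(e)$, this proves \eqref{logeq}.

For \eqref{revh}, enlarge $\delta$ by a constant factor so that $\int_{2D}\mu^-\le1$. On $2D$ write $\phi=\phi_1+\phi_2+\phi_3$, where $-\Delta\phi_2=\mu^-$ and $\Delta\phi_3=\operatorname{div}X$ with zero boundary values. The inequalities of Brezis-Merle \cite[Theorem 1]{BM} and Trudinger bound the means over $2D$ of $\exp(2|\phi_2|)$ and $\exp(2|\phi_3|)$. The function $\phi_1$ is subharmonic, so $\phi_1(x)\le\fint_{B_r(x)}\phi+C$ for $x\in D$. Integrating $\exp\phi$ over $D$ gives \eqref{revh}.
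\end{proof}

\section{Almost Harmonic Maps}\label{elliptic}

Throughout this section $u:\overline B_8\to\mN$ is smooth and
\begin{equation}\label{hyp}
E(u;B_8)\le\Lambda,\quad E(u;B_8\setminus B_\epsilon)\le E_0,\quad\|\tau\|_{L^2(B_8)}\le\epsilon,\quad\|u-y\|_{L^2(B_8)}\le\epsilon .
\end{equation}
Constants depend on $\mN$, $E_0$ and $\Lambda$, and $\epsilon$ is sufficiently small.

\subsubsection*{Observations}
(1) By Lemma \ref{small}(a), $\sup_{|z|=r}|u-y|+\|\nabla u\|_{L^2(B_6\setminus B_r)}\lesssim\epsilon/r$ for $2\epsilon\le r\le6$. Fix a large constant $C_0$. We call $r\in[\epsilon^2,C_0\epsilon]$ a \emph{core radius} if, on $B_6\setminus B_{r/2}$, the map $u$ takes values in $V$ and has energy at most $E_0$. Thus $C_0\epsilon$ is a core radius, and we write $B_*=B_{C_0\epsilon}$. We restrict $K$ to $B_6$. It is then supported in $\overline B_{r/2}$ for every core radius $r$, and $\|K\|_{L^1}\lesssim1$. Its moments are
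\[
m=\int K,\qquad p=-\frac1{4\pi}\int zK,\qquad q=-\frac1{4\pi}\int\zb K .
\]
Reflection exchanges $p$ and $q$.

(2) Let $\tilde\chi$ equal $1$ on $B_4$ and be supported in $B_6$. Write $\tilde\chi\Phi$ as the Cauchy transform of its $\zb$-derivative. For measurable $S\subset B_r$, $r\le4$, we have $\int_S|z-z'|^{-1}dz\lesssim|S|^{1/2}\min(1,r/|z'|)$. Therefore
\begin{equation}\label{hopf}
\int_S|\Phi|\lesssim|S|^{1/2}\Big(\big\|\min(1,r/|z|)\,\tau\big\|_{L^2(B_8)}+\epsilon^2\Big)\lesssim\epsilon|S|^{1/2}.
\end{equation}
It follows that $\|\Phi\|_{L^s(B_4)}\lesssim_s\epsilon$ for $s<2$. By H\"older's inequality,
\begin{equation}\label{rem}
\big\||u-y|(|\tau|+|\Phi|)\big\|_{L^{6/5}(B_4)}\lesssim\epsilon^{4/3}.
\end{equation}
Integrating \eqref{hopf} over the level sets of the bounded function $|u-y|$ gives
\begin{equation}\label{layer}
\int_{B_r}\big(|u-y||\tau|+|u-y|^2|\Phi|\big)\lesssim\epsilon\|u-y\|_{L^2(B_r)} .
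\end{equation}

\subsection{Separating the Two Orientations}
For a disc $D\subset B_4$ of radius $r$, define
\[
F(D)=r\exp\fint_D\log(f+\epsilon),\qquad G(D)=r\exp\fint_D\log(g+\epsilon).
\]

\begin{lemma}\label{means}
There are constants $C_1$ and $\gamma_1\in(0,\frac13]$ such that:
\begin{itemize}
\item[(a)] $r\epsilon\le F(D)\lesssim1$ and $F(D)G(D)\lesssim\epsilon r$;
\item[(b)] $|\log(F(D')/F(D))|\le C_1(1+\log(r/r'))$ if $D'\subset D$ has radius $r'$;
\item[(c)] $\|f\|_{L^2(D)}\lesssim F(D)$ if $2D\subset B_4$ and $E(u;2D)\le E_0$;
\item[(d)] $\|f\|_{L^1(D)}\lesssim rF(D)^{\gamma_1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from Jensen's inequality and \eqref{hopf}.

Take $\delta=\epsilon$ in \eqref{logeq}. Since $0\le\phi\le2f/\epsilon$, Observation (1) gives $\|\phi\|_{L^2(B_6\setminus B_4)}\lesssim1$. Testing with $\tilde\chi$ gives $\int\tilde\chi\mu\lesssim1$, and hence $\int\tilde\chi|\mu|\lesssim1$. So $\Delta(\tilde\chi\phi)$ is the sum of a function bounded in $L^1$ and the divergence of a field bounded in $L^2$. Consequently $\int_D|\nabla\phi|\lesssim r$ for all $D$. By Poincar\'e's inequality, $\log(f+\epsilon)$ is bounded in $\mathrm{BMO}(B_4)$.

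This gives (b), and (c) follows from (b) and \eqref{revh}. By the John-Nirenberg inequality, $\fint_D(rf)^s\lesssim F(D)^s$ for some $s\in(0,1)$. Interpolating with $\fint_D(rf)^2\lesssim1$ gives (d).
\end{proof}

\begin{lemma}\label{quant}
\begin{itemize}
\item[(a)] Let $\rho\in(0,1]$. Suppose that $u(2D)\subset V$ for each disc $D$ centered in $\overline B_*$ with radius in $(\rho\epsilon,\epsilon/10]$ and $E(u;10D)\le E_0$. Then there is an integer $n$ such that, for all continuous $k$ vanishing on $V$,
\[
\Big|\int_{B_*}k(u)g^2-n\int_\mN k\Big|\lesssim\rho\,\epsilon^2\sup|k| .
\]
\item[(b)] If $F(B_*)\ge\epsilon^{1/4}$, the same conclusion holds for all continuous $k$, with $\rho$ replaced by $\epsilon^{\gamma_2}$, where $\gamma_2=\min(1,1/(8C_1))$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $r(x)=\sup\{r\le\epsilon:E(u;B_r(x))\le E_0\}$ is positive and $1$-Lipschitz. By Vitali's lemma, $\overline B_*$ is covered by finitely many open discs $D_j$ with centers $x_j\in\overline B_*$ and radii $r_j=r(x_j)/10$, such that the discs $\frac15D_j$ are disjoint. Either $r_j=\epsilon/10$, or $10D_j$ has energy $E_0$. Hence each dyadic range contains a bounded number of the $r_j$. Write $F_j=F(D_j)$, $G_j=G(D_j)$ and $\mu_j=\min(F_j,G_j)$. Lemma \ref{means}(a) gives
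\begin{equation}\label{sum}
\sum_{r_j\le r}\mu_j\lesssim\sqrt{\epsilon r}.
\end{equation}

By Lemma \ref{means}(b),(c), we can choose concentric discs $D_j\subset D_j'\Subset2D_j$ with $\int_{\partial D_j'}|\nabla u|\lesssim F_j+G_j$. Let $U$ be the union of those $D_j'$ for which $G_j>F_j$. Suppose that the boundary of one of them meets $\partial U$ at a point of $\overline B_*$. That point lies in some $D_i$ with $G_i\le F_i$. Since $r_i\asymp r_j$, Lemma \ref{means}(b) gives $F_j+G_j\lesssim\mu_j$. Thus the circle $\partial D_j'$ contributes $O(\mu_j)$ to $\int_{\partial U\cap\overline B_*}|\nabla u|$. Moreover,
\[
g^2=-(f^2-g^2)1_U+\big(f^21_U+g^21_{U^c}\big).
\]
On $B_*$, the last bracket is bounded by a sum of functions supported in the discs $2D_j$, with integrals $O(\mu_j^2)$.

In (a), the set $u^{-1}(\mN\setminus V)$ lies in $B_*$ and meets $2D_j$ only if $r_j\le\rho\epsilon$. The claim follows from \eqref{sum} and Lemma \ref{degree} with $\mathcal M=\mN\setminus\overline V$.

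In (b), if $r_j\ge\epsilon^{1+\gamma_2}$, then $F_j\gtrsim\epsilon^{3/8}$ by Lemma \ref{means}(b). Hence $G_j\lesssim\epsilon^{5/8}r_j$, and $G_j<F_j$. So $U$ is made of smaller discs, whose centers lie in $\overline B_{2\epsilon}$. Therefore $\overline U\subset B_*$ and $\sum_j\mu_j\lesssim\epsilon^{1+\gamma_2/2}$. Now apply Lemma \ref{degree} with $\mathcal M=\mN$.
\end{proof}

The hypothesis of (a) is empty when $\rho=1$. Taking $k=\Delta_\mN\Xi$ there and in the reflected statement, we obtain
\begin{equation}\label{mono}
|m|\lesssim\epsilon^2 .
\end{equation}
The bounds \eqref{rem} and \eqref{mono} remain true when $\epsilon$ is not small, since $\|\Phi\|_{L^1}+|m|\lesssim1$.

\subsection{The Field Outside the Core}
Split $w=\ws+\wg$, where $\ws=\frac1{2\pi}\log|\cdot|*K$. Outside the support of $K$,
\[
\ws=\frac m{2\pi}\log|z|+\frac pz+\frac q\zb+\cdots .
\]
In particular, by \eqref{stokes} and \eqref{mono},
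\begin{equation}\label{ws}
\int_{B_r}\ws_\zb=\pi p\quad(r\ge\text{a core radius}),\qquad|\ws_\zb|\lesssim\frac{|q|}{|z|^2}+\frac{\epsilon^2}{|z|^3}\quad\text{on }B_2\setminus B_* .
\end{equation}

\begin{lemma}\label{far}
\begin{itemize}
\item[(a)] $|\wg|\lesssim\epsilon$ on $B_4$, and $\|\nabla\wg\|_{L^2(B_\rho)}\lesssim\epsilon\rho^{7/8}$ for $\rho\le2$.
\item[(b)] For $C_0\epsilon\le\theta\le\frac12$ and $a\in\mathbb C$,
\[
\int_{B_2}|\wg_\zb-a|^2\lesssim\int_{B_2\setminus B_\theta}|w_\zb-a|^2+\theta\int_{B_1}|z||\tau|^2+C_\theta\big(|q|^2+\epsilon^{8/3}\big).
\]
\item[(c)] Let $r$ be a core radius and $H=(F(B_r)+G(B_r))^{\gamma_1}$. Then $\|u-y\|_{L^2(B_r)}\lesssim Hr$, and
\begin{gather}
|p|\lesssim r\|f\|_{L^2(B_{2r}\setminus B_r)}+r^2\epsilon\lesssim rF(B_r),\qquad|q|\lesssim rG(B_r),\label{pF}\\
w=\frac pz+\frac q\zb+O\Big(\frac{Hr^2}{|z|^2}+\epsilon\Big)\qquad\text{for }r\le|z|\le2 .\label{exp}
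\end{gather}
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have $\Delta\wg=\mathcal T$ and $\|\mathcal T\|_{L^{16/9}(B_4)}\lesssim\epsilon$, and $|\wg|\lesssim\epsilon$ on $\partial B_4$. Elliptic estimates bound $\wg$ in $L^\infty(B_4)\cap W^{1,16}(B_2)$ by $C\epsilon$.

(b) The function $\wg_\zb-a$ has $z$-derivative $\mathcal T/4$. Multiply it by $\chi(\cdot/\theta)$ and invert $\partial_z$. On $B_{2\theta}$, the inverse maps $L^{6/5}$ to $L^2$ with norm $O(\theta^{1/3})$. Also $\|\tau\|_{L^{6/5}(B_{2\theta})}\lesssim\theta^{1/6}\||z|^{1/2}\tau\|_{L^2(B_1)}$. The claim now follows from \eqref{rem} and \eqref{ws}.

(c) For $r<\rho<2r$, integrating $z\Delta w$ over $B_\rho$ gives
\[
-4\pi p+\int_{B_\rho}z\mathcal T=4\pi[z^2w_z]_\rho .
\]
Averaging in $\rho$ and using Lemma \ref{means} yields \eqref{pF}.

By Lemma \ref{means}(d) and the Sobolev-Poincar\'e inequality, $u$ and $w$ are within $CHr$ of constants in $L^2(B_r)$. On $B_4\setminus B_{r/2}$ we have $w=w^0+O(\epsilon)$, where $w^0=\ws-\frac m{2\pi}\log|z|$. This function is harmonic for $|z|>r/2$, vanishes at infinity, and has zero circular means. Since $H\gtrsim\epsilon$, both $w$ and $w^0$ are $O(Hr)$ in $L^2(B_r\setminus B_{r/2})$. On that annulus $|w|\asymp|u-y|$, which gives the bound on $u-y$. The Fourier series of $w^0$ gives \eqref{exp}.
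\end{proof}

\subsection{The Energy and the Force Inside the Core}
Fix
\[
\gamma=\tfrac12\min(\gamma_2,\gamma_1/10).
\]
The next proposition says that the smaller of the two energies stores almost nothing in the core beyond a whole number of quanta.

\begin{prop}\label{energy}
Suppose that $G(B_*)\le F(B_*)$. Then $|q|\lesssim\epsilon^2$ and
\[
\dist\Big(\int\chi\,\big(g^2-|\wg_\zb|^2\big),\ |\mN|\Z\Big)\lesssim\epsilon^{2+2\gamma}.
\]
The hypothesis holds for $u$ or for its reflection. It holds for $u$ whenever $|p|\ge\epsilon^{1+\gamma}$, and in that case $F(B_*)\ge\epsilon^{1/4}$.
\end{prop}
\begin{proof}
Write $F=F(B_*)$ and $G=G(B_*)$, so that $FG\lesssim\epsilon^2$. The bound on $q$ and the last assertion follow from \eqref{pF}.

Put $\rho_0=\epsilon^{\gamma_1/8}$. By \eqref{ws}, $|\ws_\zb|\lesssim\epsilon^{3/2}$ on $B_2\setminus B_{\rho_0}$. With Lemma \ref{far}(a), this lets us choose $\rho\in[\rho_0,2\rho_0]$ such that
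\begin{equation}\label{circle}
\rho\,[\,|w_\zb|\,]_\rho\lesssim\epsilon^{1+2\gamma}.
\end{equation}
The same bounds, with $g^2=(1+O(|w|^2))|w_\zb|^2$ outside $B_*$, give
\[
\int\chi(g^2-|\wg_\zb|^2)=\int_{B_\rho}g^2+O(\epsilon^{2+2\gamma}).
\]
It remains to show that $\int_{B_\rho}g^2$ is within $C\epsilon^{2+2\gamma}$ of $|\mN|\Z$.

\emph{Case 1: $F\ge\epsilon^{1/4}$.} Here $G\lesssim\epsilon^{7/4}$. Lemmas \ref{means} and \ref{far}(a) give $\|\ws_\zb\|_{L^2(2B_*\setminus B_*)}\lesssim\epsilon^{7/4}$. Outside $B_*$, the function $\ws_\zb$ is antiholomorphic and vanishes at infinity. So its $L^2$ norm on $B_{2r}\setminus B_r$ does not increase with $r$. Therefore
\[
\int_{B_\rho\setminus B_*}g^2\lesssim\epsilon^{7/2}|\log\epsilon|+\epsilon^2\rho^{7/4}.
\]
By Lemma \ref{quant}(b), there is an integer $n$ such that, for all continuous $k$,
\begin{equation}\label{case1}
\int_{B_\rho}k(u)g^2=n\int_\mN k+O(\epsilon^{2+2\gamma}\sup|k|).
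\end{equation}
Take $k=1$.

\emph{Case 2: $F<\epsilon^{1/4}$.} Lemma \ref{far}(c) applies with $r=C_0\epsilon$ and $H\lesssim\rho_0^2$. It gives
\[
\|u-y\|_{L^2(2B_*)}\lesssim\epsilon\rho_0^2,\qquad\|u-y\|_{L^2(B_\rho)}\lesssim\epsilon\rho_0,\qquad\sup_{|z|=\rho}|w|\lesssim\epsilon .
\]
Integrating \eqref{virial} over $B_\rho$ and using \eqref{layer} and \eqref{circle}, we find
\[
\int_{B_\rho}k_0(u)g^2=O(\epsilon^{2+2\gamma}).
\]
By Lemma \ref{small}(a) and the first of the three bounds, the hypothesis of Lemma \ref{quant}(a) holds with parameter $\rho_0$. Apply that lemma to $k=1-k_0$, whose integral is $|\mN|$, and add the two results.
\end{proof}

We next estimate the force that the core exerts on the dipole $p$. Define the weight
\[
\omega_\lambda(z)=\min(1,\lambda/|z|)^{1/2}.
\]

\begin{prop}\label{force}
Suppose in addition that, for some $\lambda,\delta\in[\epsilon^{1+\gamma},\epsilon]$,
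\begin{equation}\label{hyp2}
E(u;B_8\setminus B_\lambda)\le E_0,\qquad\int_{B_8}\omega_\lambda|u-y|^2\le\lambda^2,\qquad\int_{B_8}\omega_\lambda|\tau|^2\le\delta^2 .
\end{equation}
Then $r_*=C_0\lambda$ is a core radius. If $|p|\ge\epsilon^{1+\gamma}$, then
\[
\Big|4\pi[w_\zb]_1-\int_{B_1\setminus B_{r_*}}\frac{d\Xi(\tau)}{\zb}\Big|\lesssim\delta\Big(\frac\lambda{|p|}\Big)^{1-\gamma}.
\]
\end{prop}
\begin{proof}
Lemma \ref{small}(a) gives $|u-y|\lesssim(\lambda/|z|)^{3/4}$ for $2\lambda\le|z|\le6$. This proves the first claim, $C_0$ being large. By \eqref{hopf},
\begin{equation}\label{hopf2}
\int_S|\Phi|\lesssim\delta\,(r/\lambda)^{1/4}|S|^{1/2}\qquad\text{for }S\subset B_r,\ \lambda\le r\le4 .
\end{equation}
Define
\[
Z(r)=4\pi[w_\zb]_r-\int_{B_r\setminus B_{r_*}}\frac{d\Xi(\tau)}\zb .
\]
By \eqref{stokes}, \eqref{lap} and a sum over dyadic annuli, for $r_*\le r\le1$,
\[
|Z(r)-Z(r_*)|\lesssim\int_{B_1\setminus B_{r_*}}\frac{|u-y||\Phi|}{|z|}\lesssim\delta .
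\]
So it suffices to estimate $Z$ at any one radius. Write $F=F(B_{r_*})$ and $G=G(B_{r_*})$. By \eqref{pF} and Lemma \ref{means}(a), $F\gtrsim|p|/\lambda\ge\epsilon^\gamma$ and $G\lesssim\epsilon^{2-\gamma}$. We prove two bounds.

\emph{The first bound is $|Z|\lesssim\delta/F$.} Let $D$ be a disc of radius $r_*/10$ in $B_{3r_*}\setminus B_{3r_*/4}$. By \eqref{hopf2},
\[
\int_D(f+\epsilon)(g+\delta)\lesssim\lambda\delta+\epsilon\lambda G\lesssim\lambda\delta .
\]
Jensen's inequality and Lemma \ref{means}(b) then give $\exp\fint_D\log(g+\delta)\lesssim\delta/F$. By the reflection of \eqref{revh}, $\|g\|_{L^2(B_{2r_*}\setminus B_{r_*})}\lesssim\lambda\delta/F$. Hence $|Z(r)|\lesssim\delta/F$ for some $r\in[r_*,2r_*]$.

\emph{The second bound is $|p||Z|\lesssim H\lambda\delta$, where $H=F^{\gamma_1}$.} Integrate \eqref{virial} over the disc $B_\rho$ chosen in \eqref{circle}. We are in Case 1 of the previous proof and $\int_\mN k_0=0$. By \eqref{case1}, the term containing $k_0$ is $O(\epsilon^{2+2\gamma})$.

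The other terms on the right contribute $O(\delta\|u-y\|_{L^2(B_{r_*})})=O(H\lambda\delta)$ over $B_{r_*}$. This follows as in \eqref{layer}, using \eqref{hopf2}. Outside $B_{r_*}$, \eqref{exp} and $|q|\lesssim\epsilon\lambda$ give
\[
\Big|w-\frac pz\Big|+|w|^2\lesssim\frac{H\lambda^2}{|z|^2}+\epsilon .
\]
By \eqref{hyp2} and \eqref{hopf2},
\[
\int_{B_\rho\setminus B_{r_*}}(|\tau|+|\Phi|)\Big(\frac{H\lambda^2}{|z|^2}+\epsilon\Big)\lesssim H\lambda\delta+\epsilon^2\rho .
\]
So the right side of the integrated identity equals
\[
\bar p\int_{B_\rho\setminus B_{r_*}}\frac{d\Xi(\tau)}\zb+O(H\lambda\delta+\epsilon^{2+2\gamma}).
\]
By \eqref{stokes} and \eqref{circle}, the left side equals $4\pi\bar p[w_\zb]_\rho+O(\epsilon^{2+2\gamma})$. Since $\epsilon^{2+2\gamma}\le|p|\delta\lesssim H\lambda\delta$, the second bound follows.

Together, the two bounds give
\[
|Z(1)|\lesssim\delta\min\big(F^{-1},F^{\gamma_1}\lambda/|p|\big)\le\delta(\lambda/|p|)^{1/(1+\gamma_1)} .
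\]
Since $|p|\lesssim\lambda$, this implies the claim.
\end{proof}

\section{LLG}\label{flow}

Let $u$ be the solution of \cite{LZ}, and translate a singular point to $(0,0)$. Near this point $u$ has energy at most $\Lambda$ and is smooth except at the point itself. By \eqref{bal}, $|\tau|^2$ is integrable in space and time there. The identity \eqref{bal} also shows that the defects
\[
\mathfrak m_-=\lim_{t\uparrow0}\int\varphi\,g^2(t)-\int\varphi\,g^2(0),\qquad\mathfrak m_+=\lim_{t\uparrow0}\int\varphi f^2(t)-\int\varphi f^2(0)
\]
exist. They do not depend on the cutoff $\varphi$, which equals $1$ near $0$ and has small support. Their sum is positive because energy concentrates.

Let $u^R(z,t)=u(Rz,R^2t)$ and $Q=B_{10}\times[-100,0)$. We say that we work \emph{at scale $R$} when $\tau,w,p,\dots$ refer to $u^R$. At scale $R$, put
\[
\mD(R)^2=\iint_Q|\tau|^2+E(u^R(0);B_{10}).
\]
This tends to $0$ with $R$. It is positive, because a solution that is independent of time near $(0,0)$ is not singular there. Integrate \eqref{bal} from $t$ to $0$ against a cutoff that equals $1$ on $B_9\setminus B_\lambda$ and is supported in $B_{10}\setminus B_{\lambda/2}$. For $0<\lambda<1$ and $-100\le t\le0$, this gives
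\begin{equation}\label{ext}
E(u^R(t);B_9\setminus B_\lambda)\lesssim\mD(R)+\frac1\lambda\Big(\int_{-100}^0\int_{B_\lambda}|\tau|^2\Big)^{1/2}.
\end{equation}
From now on constants may depend on the solution, but not on $R$. They depend on the small parameters $\theta$ and $\eta$ only where indicated.

\subsection{A First Decay Estimate}
\begin{lemma}\label{decay}
We have $\mathfrak m_\pm\in|\mN|\Z$, and $\mD(R)\lesssim_\eta R^{1-\eta}$ for every $\eta>0$.
\end{lemma}
\begin{proof}
Let $R\to0$ along any sequence, write $\mD=\mD(R)$, and work at scale $R$. By Poincar\'e's inequality at $t=0$ and the equality $|u_t|=|\tau|$, there is $y\in\mN$ with $\sup_t\|u^R(t)-y\|_{L^2(B_{10})}\lesssim\mD$. By \eqref{ext}, hypothesis \eqref{hyp} holds at each time with
\[
\epsilon(t)=C\mD+\|\tau(t)\|_{L^2(B_8)} .
\]
By Lemma \ref{small}(b), $K$ is supported where $|z|\lesssim\mD$. The same lemma shows that a subsequence of $w/\mD$ converges smoothly away from $z=0$, up to $t=0$. The limit $v$ is bounded in $L^\infty_tL^2_z(B_4\times[-16,0])$.

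Test \eqref{heat} with a function that is independent of $z$ near $z=0$. By \eqref{mono} and \eqref{rem}, the right side contributes $O(\mD^{4/3})$. A logarithmic cutoff shows that such test functions approximate every test function in $L^2_tH^2_z\cap H^1_tL^2_z$. Hence $v_t=c\Delta v$ across $z=0$ as well. In particular $|\nabla v|+|v_t|\lesssim1$ on $B_2\times[-4,0)$.

Fix a small $\theta$ and pass to scale $\theta R$. On $(B_2\setminus B_{\theta^2})\times[-2,0]$ we now have
\[
|\nabla w|+|w_t|\le(C\theta+o(1))\mD .
\]
Choose $t\in[-2,-1]$ with $\|\tau(t)\|_{L^2(B_8)}\le\mD$. Then \eqref{hyp} holds at time $t$ with $\epsilon=C\mD/\theta$. Apply Proposition \ref{energy}, and then Lemma \ref{far}(b) with $a=0$ and $\theta^2$ in place of $\theta$. One of the numbers $\int\chi f^2(t)$ and $\int\chi g^2(t)$ is therefore within $(C\theta^2+o(1))\mD^2$ of $|\mN|\Z$. By \eqref{jac}, so is the other.

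On the other hand, \eqref{bal} gives
\[
\int\chi g^2(t)=\mathfrak m_-+\int\chi g^2(0)+\frac\alpha2\int_t^0\!\!\int\chi|\tau|^2+O\big((\theta^2+o(1))\mD^2\big),
\]
and likewise for $f$. The last three terms tend to $0$, so $\mathfrak m_\pm\in|\mN|\Z$. It follows that the two nonnegative integrals on the right are at most $(C\theta^2+o(1))\mD^2$. Thus
\[
\limsup_{R\to0}\mD(\theta R/10)/\mD(R)\le C\theta .
\]
Iterating this with a small fixed $\theta$ proves the lemma.
\end{proof}

By Morrey's lemma, $u(\cdot,0)$ is H\"older continuous. From now on $y=u(0,0)$. At each small scale $R$, hypothesis \eqref{hyp} then holds with $\epsilon(t)=C_\eta R^{1-\eta}+\|\tau(t)\|_{L^2(B_8)}$. Rescale $u$ once so that $Q$ is a small enough neighborhood of the singular point. In the original variables, Lemma \ref{small}(b) gives
\begin{equation}\label{crude}
|\nabla^k(u-y)|\lesssim_{k,\theta,\eta}|z|^{1-k-\eta}\ \text{ for }|z|\ge\theta|t|^{1/2},\qquad K=0\ \text{ unless }|z|\lesssim_\eta|t|^{1-\eta}.
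\end{equation}

\subsection{The Linear Equation Outside the Parabola}
\subsubsection*{Notation}
Write $R=e^{-\sigma/2}$, and fix $\kappa=\gamma/100$. For $\sigma\ge1$ define
\[
\xi_0(\sigma)^2=\frac1{\sigma R^2}\int_{-R^2}^0\int_{B_R}|\tau(u)|^2,\qquad\xi(\sigma)=\sup_{\sigma'\ge1}e^{-\kappa|\sigma-\sigma'|}\xi_0(\sigma'),\qquad\zeta=R\,\xi(\sigma).
\]
The function $\log\xi$ is $\kappa$-Lipschitz. By Lemma \ref{decay}, the supremum is attained. It is attained at a \emph{contact point}, that is, a point where $\xi=\xi_0$. At scale $R$,
\[
R^{1+2\kappa}\lesssim\zeta\lesssim_\eta R^{1-\eta},\qquad\iint_Q|\tau|^2\lesssim\sigma\zeta^2 .
\]
We put $L=\log(1/\zeta)$, so that $L\asymp\sigma$. We always take $\sigma$ large.

Set $\epsilon=R^{1-\gamma/4}$. Then $\epsilon^{1+\gamma}\le R^{1+\gamma/2}$, which is smaller than $\zeta$ by a power of $R$. At scale $R$, call $t\in[-9,0)$ \emph{good} if $\|\tau(t)\|_{L^2(B_8)}\le\epsilon$. At good times \eqref{hyp} holds with this $\epsilon$. The remaining times have measure $O(R^{\gamma/3})$.

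Suppose that a function of $t$ has $L^2$ norm $O_\eta(R^{1-\eta})$ for every $\eta>0$. Its integral over the times that are not good is then $O(R^{1+\gamma/7})$, which is again smaller than $\zeta$ by a power of $R$. We discard such integrals without further comment. This applies, for instance, to $p$ and $q$, by \eqref{crude}.

In the original variables, put
\[
\hat p(\sigma)=e^\sigma p(-e^{-\sigma}),\qquad\hat q(\sigma)=e^\sigma q(-e^{-\sigma}).
\]
At scale $R$ this means $p(t)=R|t|\,\hat p(\sigma-\log|t|)$.

\begin{lemma}\label{inertia}
Work at scale $R$ and set $p(0)=q(0)=0$. If each of $t,t'$ is good or zero, then
\[
|p(t)-p(t')|+|q(t)-q(t')|\lesssim\zeta\big(|t-t'|^{1/2}+\sigma^{-1}\big).
\]
In particular, $|p|+|q|\lesssim\zeta$ at good times, and $\int_{\sigma-1}^{\sigma}(|\hat p|+|\hat q|)\lesssim\xi(\sigma)$.
\end{lemma}
\begin{proof}
Consider the annulus $\epsilon^{3/4}<|z|<\epsilon^{1/2}$. By \eqref{exp}, $w-p/z-q/\zb$ has $L^2$ norm $O(\epsilon^{5/4})$ there. At $t=0$ this holds because $|w|\le\epsilon$. The functions $1/z$ and $1/\zb$ are orthogonal on the annulus, and their norms are comparable to $\sqrt\sigma$. Finally, $\|w(t)-w(t')\|_{L^2(B_1)}\lesssim\sqrt\sigma\zeta|t-t'|^{1/2}$.
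\end{proof}

\begin{lemma}\label{outer}
There are functions $a(\sigma)$ and $b(\sigma)$, satisfying
\begin{equation}\label{ab}
a'=\frac{\hat p}{4c},\qquad b'=\frac{\hat q}{4c},
\end{equation}
such that at scale $R$, for $\theta\le|z|\le10$, $-100\le t\le0$ and $\sigma$ large in terms of $\theta$,
\[
|w_\zb-Ra(\sigma)|+|w_z-Rb(\sigma)|+|\nabla^2w|+|w_t|\lesssim_\theta\zeta .
\]
\end{lemma}
\begin{proof}
We use the original variables. The kernel $\mathcal G(z,t)=(4\pi ct)^{-1}\exp(-|z|^2/4ct)$ of $\partial_t-c\Delta$ satisfies $|\nabla^k\mathcal G|\lesssim(|z|+t^{1/2})^{-2-k}$, because $\Re c>0$. Define
\[
W(z,t)=-4\pi c\int_{-1}^t\big(p(t')\,\mathcal G_z+q(t')\,\mathcal G_\zb\big)(z,t-t')\,dt' .
\]
Apply Duhamel's formula to $\chi w$, using \eqref{heat}. The initial value and the cutoff contribute a function that is smooth near $(0,0)$. In the term containing $K$, expand $\mathcal G$ to first order in the position of the source. The first order part is $W$. By \eqref{rem}, \eqref{mono} and \eqref{crude}, for small $\rho$,
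\[
\int_{-\rho^2}^0\Big(\int_{B_\rho}|\mathcal R|+|m|+\rho^{-2}\int|z|^2|K|\Big)dt\lesssim\rho^{13/4}.
\]

Let $r=|z|\ge\theta|t|^{1/2}$ be small. Within parabolic distance $r/4$ of $(z,t)$, we have $K=0$ and $|\nabla^j\mathcal R|\lesssim_{\theta,\eta}r^{1-j-\eta}$. Elsewhere, the parabolic distance from $(z,t)$ to a source $(z',t')$ is $\gtrsim_\theta r+|z'|+|t'|^{1/2}$. Summing over dyadic $\rho\ge r$, we obtain
\[
|\nabla^k(w-W)|\lesssim_\theta r^{5/4-k}\qquad(k=2,3).
\]
The equation bounds $\partial_t(w-W)$ and $\partial_t\nabla(w-W)$ in the same way. Hence $(w-W)_\zb=a_0+O_\theta(r^{1/4})$ and $(w-W)_z=b_0+O_\theta(r^{1/4})$, with constants $a_0$ and $b_0$. Define
\[
a=a_0+\frac1{4c}\int_0^\sigma\hat p,\qquad b=b_0+\frac1{4c}\int_0^\sigma\hat q .
\]

Now let $\theta R\le|z|\le10R$ and $|t|\le100R^2$. For $|t'|\ge200R^2$,
\[
-4\pi c\,\mathcal G_{z\zb}(z,t-t')=\frac1{4c\,t'^2}+O\Big(\frac{R^2}{|t'|^3}\Big),\qquad|\mathcal G_{zz}|+|\mathcal G_{\zb\zb}|\lesssim\frac{R^2}{|t'|^3}.
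\]
For smaller $|t'|$, these kernels are $O_\theta(R^{-4})$. Together with the bound on $\nabla^3\mathcal G$, this shows that $|W_\zb-(a-a_0)|$, $|W_z-(b-b_0)|$ and $R|\nabla^2W|$ are all
\[
\lesssim_\theta\int_0^\infty e^{-|\sigma-\sigma'|/2}(|\hat p|+|\hat q|)(\sigma')\,d\sigma'\lesssim\xi(\sigma).
\]
Since $W_t=c\Delta W$ for $z\ne0$ and $R^{1/4}\lesssim\xi$, rescaling completes the proof.
\end{proof}

Note that $|a|+|b|\lesssim_\eta R^{-\eta}$. At scale $R$ we abbreviate $a=a(\sigma)$, which is a constant. Lemmas \ref{far}(b), \ref{inertia} and \ref{outer} give, at good times,
\begin{equation}\label{wr}
\int_{B_2}|\wg_\zb-Ra|^2\lesssim\theta\int_{B_1}|z||\tau|^2+C_\theta\zeta^2 .
\end{equation}
Define the modulated energy
\[
\mathcal F(t)=\int\chi\big(g^2-2\Re(R\bar a\,w_\zb)+R^2|a|^2\big)-\mathfrak m_-\qquad(-9\le t<0).
\]
By \eqref{bal}, its flux is $-2\Re\int\chi_\zb\,w_t\,\overline{(\varrho w_\zb-Ra)}$. So Lemma \ref{outer} gives
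\begin{equation}\label{Fdot}
\mathcal F'=-\frac\alpha2\int\chi|\tau|^2+O(\zeta^2),\qquad-\zeta^2\le\lim_{t\uparrow0}\mathcal F(t)\le o(1).
\end{equation}
For the limit, we used that the integrand at $t=0$ is $|w_\zb-Ra|^2+O(|w|^2|w_\zb|^2)$.

In particular $\mathcal F=o(1)$. Combine Proposition \ref{energy} with \eqref{ws}, \eqref{wr} and $\mathfrak m_-\in|\mN|\Z$. At every good time with $G(B_*)\le F(B_*)$, we get
\begin{equation}\label{store}
\big|\mathcal F+2\pi\Re(R\bar a\,p)\big|\lesssim\theta\int_{B_1}|z||\tau|^2+C_\theta\zeta^2 .
\end{equation}

\subsection{The Motion of the Dipole}
We continue at scale $R$. Call $\lambda\in[\zeta,\sigma\zeta]$ \emph{admissible} if
\[
\iint_Q\omega_\lambda|\tau|^2\le\lambda^2/C_2,
\]
where $C_2$ is a large fixed constant. In that case \eqref{hyp2} holds at good times, with $\delta=\max(\zeta,\|\omega_\lambda^{1/2}\tau\|_{L^2(B_8)})$. The first condition follows from \eqref{ext}. The second follows from $|u_t|=|\tau|$ and $\int\omega_\lambda|u^R(0)-y|^2\lesssim\lambda^{1/2}\epsilon^2=o(\lambda^2)$.

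For admissible $\lambda$, put $r_*=C_0\lambda$ and $L_*=\log(1/r_*)=L+O(\log\sigma)$. Define
\[
P(t)=\frac1{2\pi L_*}\int_{B_1\setminus B_{r_*}}\frac{w-Ra\zb}{\zb},\qquad X(t)=\frac1c\int_{B_1\setminus B_{r_*}}\frac{w_t}\zb .
\]
Then
\begin{equation}\label{Pdot}
P'=\frac{cX}{2\pi L_*},\qquad|X|\lesssim\sqrt\sigma\,\|\tau\|_{L^2(B_1)},\qquad\|P'\|_{L^2(-9,0)}\lesssim\zeta .
\end{equation}
At good times and for $r\ge r_*$, \eqref{stokes} and \eqref{ws} give
\[
[z(w-Ra\zb)]_r=p+\frac1\pi\int_{B_r}(\wg_\zb-Ra).
\]
Integrating against $dr/r$ and using \eqref{wr}, we find
\begin{equation}\label{Pp}
|P-p|\lesssim\sigma^{-1}\big(\zeta+\||z|^{1/2}\tau\|_{L^2(B_1)}\big).
\end{equation}
At good times with $|p|\ge\epsilon^{1+\gamma}$, Proposition \ref{force} and Lemma \ref{outer} give
\begin{equation}\label{law}
|X-4\pi Ra|\lesssim\big(\zeta+\|\omega_\lambda^{1/2}\tau\|_{L^2(B_8)}\big)(\lambda/|p|)^{1-\gamma}.
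\end{equation}
A large multiple of $\sqrt\sigma\zeta$ is always admissible, and we use this value of $\lambda$ in the next two lemmas. Put
\[
\nu=\sigma^{-\gamma/4},\qquad v(\sigma)=\frac{2c\,a(\sigma)}{L(\sigma)} .
\]
The first lemma says that the dipole moves toward zero along a straight line and then stays there.

\begin{lemma}\label{line}
There is $s_\sigma\in[0,9]$ such that, at all good times,
\[
p(t)=Rv\min(t+s_\sigma,0)+O(\nu\zeta).
\]
\end{lemma}
\begin{proof}
By \eqref{Pp}, $P-p$ has $L^2$ norm $O(\sigma^{-1/2}\zeta)$ over the good times. So every time is within $\sigma^{-1/2}$ of a good time at which $|P-p|\lesssim\sigma^{-1/4}\zeta$. By \eqref{Pdot} and Lemma \ref{inertia}, this bound then holds at all good times and at $t=0$.

Let $I=\{t\in[-9,0]:|P(t)|>\nu\zeta\}$. Then $0\notin I$, and $|p|\ge\nu\zeta/2$ at the good times of $I$. With $v_*=2cRa/L_*$, \eqref{Pdot} and \eqref{law} give
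\[
\int_I|P'-v_*|\lesssim\sigma^{-1}\cdot\sqrt\sigma\zeta\cdot\sigma^{(1-\gamma)/2}\nu^{-1}=\nu\zeta .
\]
On a component of $I$ with endpoints $t_1<t_2$, it follows that $P(t)=v_*(t-t_2)+O(\nu\zeta)$. Unless the component contains $-9$, we have $|P(t_1)|=\nu\zeta$. Then $|v_*|(t_2-t_1)\lesssim\nu\zeta$, and $|P|\lesssim\nu\zeta$ on the whole component.

Let $-s_\sigma$ be the right endpoint of the component containing $-9$, and let $s_\sigma=9$ if there is none. We have shown that $P=v_*\min(t+s_\sigma,0)+O(\nu\zeta)$. Since $|P|\lesssim\zeta$, replacing $L_*$ by $L$ costs only $O(\zeta\sigma^{-1}\log\sigma)$.
\end{proof}

\begin{lemma}\label{contact}
At each large contact point, either $u$ or its reflection satisfies $|a|\asymp\sigma\xi$ and $s_\sigma<2$.
\end{lemma}
\begin{proof}
Choose a good $t\in[-2,-1]$ with $\|\tau(t)\|^2_{L^2(B_8)}\lesssim\sigma\zeta^2$. After a reflection if necessary, \eqref{store} holds at this time. At a contact point, $\int_{-1}^0\int_{B_1}|\tau|^2=\sigma\zeta^2$. So \eqref{Fdot} and \eqref{store} give
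\[
\sigma\zeta^2\lesssim R|a||p(t)|+\theta\sigma\zeta^2+C_\theta\zeta^2 .
\]
Taking $\theta$ small and then $\sigma$ large, we get $R|a||p(t)|\gtrsim\sigma\zeta^2$. In particular $|p(t)|\ge\epsilon^{1+\gamma}$. Now \eqref{Pdot} and \eqref{law} yield
\[
R|a|\lesssim\sigma\zeta\Big(1+\sigma^{-\gamma/2}\big(\zeta/|p(t)|\big)^{1-\gamma}\Big).
\]
Multiply by $|p(t)|$ and recall that $|p(t)|\lesssim\zeta$. This gives $|p(t)|\asymp\zeta$, and then $R|a|\asymp\sigma\zeta$. Finally, $|p(t)|\asymp\zeta$ and Lemma \ref{line} force $t+s_\sigma<0$.
\end{proof}

\subsection{Proof of Main Result}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{outer}, in the original variables and with $\sigma=2\log(1/|z|)$,
\begin{equation}\label{body}
|\nabla^2w(z,0)|\lesssim\frac{\xi(\sigma)}{|z|},\qquad w_\zb(z,0)=a(\sigma)+O(\xi(\sigma)).
\end{equation}

\subsubsection*{Step 1: The Case of Bounded Contact Set}
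If the contact points are bounded, then $\xi\lesssim e^{-\kappa\sigma}$. By \eqref{body}, $u(\cdot,0)$ is $C^{1,2\kappa}$ and $H^2$ near $0$. By \eqref{ext}, $\lambda_u(-R^2)\lesssim R^2\sqrt\sigma\,\xi$. This is (B), with $\kappa_0=\kappa/2$.

From now on the contact points are unbounded, and we prove (A).

\subsubsection*{Step 2: Solving the Reduced Equations}
We claim that, after a reflection if necessary,
\begin{equation}\label{asym}
\sigma a(\sigma)\to a_*\ne0,\qquad\xi\asymp\sigma^{-2},\qquad s_\sigma\to0 .
\end{equation}
Reflection exchanges $a$ and $b$. At each large contact point, Lemma \ref{contact} selects one of these two coefficients. If the selected one has the larger modulus at arbitrarily large contact points, put $\mu=\max(|a|,|b|)$. Otherwise put $\mu=\min(|a|,|b|)$.

In either case $\mu\gtrsim\sigma\xi$ at all large contact points. After a reflection, there are also arbitrarily large contact points $\sigma_0$ at which $a$ is selected and $|a|=\mu$.

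For any large $\sigma$, there is a large contact point $\sigma'$ with $\xi(\sigma)=e^{-\kappa|\sigma-\sigma'|}\xi(\sigma')$. The same identity holds at all points between $\sigma$ and $\sigma'$. So \eqref{ab} and Lemma \ref{inertia} give $|\mu(\sigma)-\mu(\sigma')|\lesssim\xi(\sigma')$. Hence
\begin{equation}\label{mu}
\mu(\sigma)\gtrsim\sigma'\xi(\sigma')\gtrsim\sigma\xi(\sigma)\qquad\text{for all large }\sigma .
\end{equation}

We now descend from $\sigma_0$ in unit steps to a large threshold $\sigma_1$ that does not depend on $\sigma_0$. We show by induction that
\begin{equation}\label{ind}
\mu(\sigma)\le2|a(\sigma)|\qquad\text{and}\qquad s_\sigma<e .
\end{equation}
This holds at $\sigma_0$. Suppose that it holds at $\sigma$. Then $\xi\lesssim|v|$ by \eqref{mu}, and $v(\sigma-1)=v(\sigma)(1+O(1/\sigma))$. Define
\[
d(\sigma)=\frac1{|v(\sigma)|}\int_{\sigma-1}^\sigma|\hat p(\sigma')+v(\sigma)|\,d\sigma',\qquad\Psi(s)=\int_0^1\min(1,se^{-x})\,dx .
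\]
Lemma \ref{line} says that $\hat p(\sigma-x)+v=v\min(1,s_\sigma e^{-x})$, up to an error $O(\nu\xi)$ in $L^1(0,2)$. Therefore
\[
d(\sigma)=\Psi(s_\sigma)+O(\nu),\qquad d(\sigma-1)=(1-e^{-1})\frac{s_\sigma}e+O(\nu).
\]
The function $\Psi$ is concave, with $\Psi(0)=0$ and $\Psi=1$ on $[e,\infty)$. So $s_\sigma/e\le\Psi(s_\sigma)\le1$, and
\begin{equation}\label{contr}
d(\sigma-1)\le\tfrac23\min(1,d(\sigma))+C\nu .
\end{equation}
In particular, $d(\sigma)\lesssim(2/3)^{\sigma_0-\sigma}+\nu$ along the descent. By \eqref{ab}, and by the reflection of Lemma \ref{line} for $b$,
\begin{equation}\label{rec}
a(\sigma-1)=a(\sigma)\Big(1+\frac1{2L}+O\Big(\frac{d(\sigma)}\sigma\Big)\Big),\qquad|b(\sigma-1)|\le|b(\sigma)|\Big(1+\frac1{2L}\Big)+C\nu\xi .
\end{equation}

If $\mu$ is the minimum, the first part of \eqref{ind} is automatic. If $\mu$ is the maximum, then $|b|/|a|\le1$ at $\sigma_0$. By \eqref{rec}, this ratio increases by at most $C(d+\nu)/\sigma$ in each step. The total increase is $O(\sigma_1^{-\gamma/4})$, which is less than $1$. So the first part of \eqref{ind} holds at $\sigma-1$. It follows that $d(\sigma-1)=\Psi(s_{\sigma-1})+O(\nu)$, and \eqref{contr} forces $s_{\sigma-1}<e$. This closes the induction.

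Let $\sigma_0\to\infty$ along a sequence whose fractional parts converge. We obtain an infinite arithmetic progression of step $1$ on which $d\lesssim\nu$ and $\xi\lesssim|v|$. On it we also have $|v|\lesssim\xi$, by Lemma \ref{inertia}. Since $L\asymp\sigma$, \eqref{rec} gives $\log|a|=O(\log\sigma)$. Hence $\log\xi=O(\log\sigma)$ and $2L=\sigma+O(\log\sigma)$. Now \eqref{rec} becomes
\[
a(\sigma-1)=a(\sigma)\big(1+\sigma^{-1}+O(\sigma^{-1-\gamma/4})\big).
\]
So $\sigma a(\sigma)$ has a nonzero limit along the progression, and $\xi\asymp\sigma^{-2}$ there. Between consecutive points, $a$ and $v$ change by a factor $1+O(1/\sigma)$, and $\xi$ by a bounded factor. Thus these conclusions, and $d\to0$, hold for all $\sigma$. This proves \eqref{asym}.

\subsubsection*{Step 3: Regularity at the Singular Time}
By \eqref{body} and \eqref{asym},
\[
|\nabla^2w(z,0)|\lesssim\frac1{|z|\log^2|z|},\qquad w_\zb(z,0)=\frac{a_*+o(1)}{2\log(1/|z|)} .
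\]
The first bound shows that $u(\cdot,0)$ is $H^2$ and $C^1$ near $0$, and that $|\nabla u(z,0)-\nabla u(0,0)|\lesssim1/|\log|z||$. The second gives the matching lower bound.

\subsubsection*{Step 4: The Size of the Concentration Region}
At scale $R$ we now have $R|a|\asymp\sigma\zeta$. By Lemma \ref{line}, $|p|\asymp\zeta$ at all good times in $[-2,-\frac19]$. The total dissipation is of order $\sigma\zeta^2$. We show that only $O(\zeta^2)$ of it takes place near the two ends of the neck $\zeta<|z|<1$. Define
\[
\omega(z)=\max\big(|z|,\ \min(1,\zeta/|z|)^{\gamma/2}\big),\qquad M(\sigma)=1+\zeta^{-2}\int_{-1}^{-1/e}\int_{B_1}\omega|\tau|^2 .
\]
Then $M\lesssim\sigma$. Suppose that $M$ is unbounded. Maximizing $e^{-\kappa|\sigma-\bar\sigma|}M(\sigma)$ for points $\bar\sigma$ where $M$ is large, we find points $\sigma$ at which $M=M(\sigma)$ is arbitrarily large and
\[
M(\sigma')\le e^{\kappa|\sigma'-\sigma|}M\qquad\text{for all }\sigma' .
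\]

Cover $Q\cap\{|z|^2\le|t|\}$ by the cylinders that define $M(\sigma+j)$, for integers $j\ge-5$. On the $j$th cylinder, $\omega$ exceeds that cylinder's own weight by at most a factor $Ce^{\gamma j}$. So this cylinder contributes at most $Ce^{-(1-\gamma-3\kappa)j}M\zeta^2$ to $\iint\omega|\tau|^2$. On the rest of $Q$, Lemma \ref{outer} gives $|\tau|\lesssim\zeta|z|^{-1-2\kappa}$. Hence
\begin{equation}\label{wdiss}
\iint_Q\omega|\tau|^2\lesssim M\zeta^2 .
\end{equation}

For $A\ge1$ we have $\omega_{A\zeta}\le A^{\gamma/2}\omega$. So $\lambda=A\zeta$ is admissible if $A^{2-\gamma/2}=CM$ with $C$ a large constant. Use this $\lambda$ in the definitions of $P$ and $X$. By \eqref{law},
\begin{equation}\label{Xerr}
\int_{-2}^{-1/9}|X-4\pi Ra|\,dt\lesssim A^{2-\gamma}\zeta .
\end{equation}
Choose good times $t_1\in[-2,-1]$ and $t_2\in[-\frac1e,-\frac19]$ at which $\int_{B_1}\omega|\tau|^2\lesssim M\zeta^2$. Estimate \eqref{store} applies at both, because $|p|\ge\epsilon^{1+\gamma}$. Together with \eqref{Fdot} and \eqref{Pp}, it gives
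\[
\frac\alpha2\int_{t_1}^{t_2}\!\!\int_{B_1}|\tau|^2\le2\pi\Re\big(R\bar a\,(P(t_2)-P(t_1))\big)+\big(C\theta M+C_\theta+C\sqrt M\big)\zeta^2 .
\]
Insert \eqref{Pdot} and \eqref{Xerr}, and recall that $\Re c=\alpha$. We obtain
\begin{equation}\label{up}
\int_{t_1}^{t_2}\!\!\int_{B_1}|\tau|^2\le\frac{8\pi R^2|a|^2}{L_*}(t_2-t_1)+\big(C\theta M+C_\theta+CA^{2-\gamma}\big)\zeta^2 .
\end{equation}

For a lower bound, note that at good times $|w_t|=(1+O(|w|^2))|\tau|$ on $B_1\setminus B_{r_*}$. By \eqref{hyp2} and the definition of $\omega$,
\[
\int_{B_1\setminus B_{r_*}}\frac{\omega+|w|^2}{|z|^2}\lesssim1 .
\]
The Cauchy-Schwarz inequality therefore gives
\[
|X|^2\le(2\pi L_*+C)\int_{B_1}\Big(1-\frac\omega2\Big)|\tau|^2 .
\]
Also $|X|^2\ge16\pi^2R^2|a|^2-8\pi R|a||X-4\pi Ra|$. Integrating over the good times and using \eqref{Xerr}, we get
\begin{equation}\label{low}
\int_{t_1}^{t_2}\!\!\int_{B_1}\Big(1-\frac\omega2\Big)|\tau|^2\ge\frac{8\pi R^2|a|^2}{L_*}(t_2-t_1)-CA^{2-\gamma}\zeta^2 .
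\end{equation}
Subtracting \eqref{low} from \eqref{up} yields
\[
M\le C\theta M+C_\theta+CM^{(2-\gamma)/(2-\gamma/2)} .
\]
For $\theta$ small and $M$ large this is false. Hence $M$ is bounded, and $\iint_Q\omega|\tau|^2\lesssim\zeta^2$ for all large $\sigma$.

Now \eqref{ext} shows that the energy of $u^R(-1)$ in $B_9\setminus B_{A\zeta}$ is at most $CA^{\gamma/4-1}+o(1)$. Taking $A$ large in terms of $E_*$ gives $\lambda_u(-R^2)\lesssim R\zeta$.

Conversely, a fixed multiple of $\zeta$ is now admissible, so we may take $r_*\asymp\zeta$. By \eqref{pF}, the energy in $B_{2r_*}\setminus B_{r_*}$ is $\gtrsim1$ at all good times in $[-2,-1]$. One of these times is within $CR^{\gamma/3}$ of $-1$. By \eqref{bal}, the energy localized to $B_{3r_*}\setminus B_{r_*/2}$ changes in between by $O(\sigma\zeta^2+\sqrt\sigma R^{\gamma/6})=o(1)$. So $\lambda_u(-R^2)\gtrsim R\zeta$ when $E_*$ is small.

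Since $R\zeta\asymp R^2/\sigma^2$, this completes the proof of (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The proof of Lemma \ref{decay} shows that the energy of $u(t)$ in $B_{|t|^{1/2}}$ tends to $\mathfrak m_++\mathfrak m_-\ge|\mN|$. For small $E_*$, the disc of radius $\lambda_u(t)$ therefore carries energy at least $|\mN|/2$. Hence $\|\nabla u(t)\|_{L^\infty}\gtrsim1/\lambda_u(t)$, and Theorem \ref{main} applies.
\end{proof}

\section*{Appendix A}
We prove Lemma \ref{small}, taking $r=1$.

For (a), the small energy estimate \cite[Lemma 2.1]{DT} states that
\[
\rho\|\nabla^2u\|_{L^2(\frac12D')}\lesssim\|\nabla u\|_{L^2(D')}+\rho\|\tau\|_{L^2(D')}
\]
on every disc $D'\subset D$ of radius $\rho$. Interpolating $\nabla u$ between $u-y$ and $\nabla^2u$, and absorbing by the usual covering argument, bounds $u-y$ in $H^2(\frac12D)$ as required.

For (b), we first show that $|\nabla u|\le C$ on the cylinder of radius $\frac34$, if $E_0$ is small. Otherwise there is a sequence of solutions with energies tending to $0$ and unbounded gradients. Maximize the product of $|\nabla u|$ and the distance to the parabolic boundary, and rescale. This gives solutions on the unit cylinder with $|\nabla u|\le2$, $|\nabla u(0,0)|=1$, and energies tending to $0$.

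By \eqref{bal}, $\iint|u_t|^2\to0$ on a smaller cylinder. So the oscillation there tends to $0$, and each solution lies in one chart. In that chart $w_t-c\Delta w=4c\Gamma(w)w_zw_\zb$ is bounded. The $L^s$ theory of $\partial_t-c\Delta$ then gives a uniform H\"older bound on $\nabla w$. This is incompatible with $|\nabla u(0,0)|=1$ and vanishing energy.

With the gradient bounded and $E_0$ small, the same reasoning places $u$ in one chart, and a bootstrap bounds all its derivatives. The equation can then be read as a linear equation for $w$ minus a constant, with controlled coefficients. Interior estimates for it give (b).

\end{document}
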